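\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Bbar}{\overline{B}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}

\title[Attracting polynomial skew products]{A short solution of the wandering domain problem for attracting polynomial skew products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
Ji and Shen proved that near an attracting invariant line $L$ of a unicritical polynomial skew product, each Fatou component extends a Fatou component of the restriction to $L$, so that none wanders. We give a short proof based on classical function theory. Derivative estimates, binding and transversality are replaced by a count of the critical points in pull-backs of exponentially small disks. The same proof settles the multicritical case, which Ji and Shen posed as a problem.
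\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
By Sullivan's theorem \cite{Su}, all Fatou components of a rational map are eventually periodic. This fails on $\mathbb{P}^2$: Astorg, Buff, Dujardin, Peters and Raissy \cite{ABDPR} found wandering components for certain polynomial skew products $(z,w)\mapsto(p(z),q(z,w))$. For a skew product, a Fatou component with bounded orbits lies over the Fatou set of $p$. The question therefore splits into cases, according to the type of a periodic component of $p$. The known counterexamples lie over parabolic basins.

We treat attracting basins, where the local normal form is
\begin{equation}\label{form}
f(z,w)=(\lambda z,F(z,w)),\qquad F(z,w)=w^d+\sum_{i=0}^{d-1}c_i(z)w^i .
\end{equation}
Here $0<|\lambda|<1$, $d\ge2$, and the $c_i$ are bounded holomorphic functions on a disk about $0$, which we rescale to the unit disk $\D$. Thus $f$ is a self-map of $\D\times\C$. It acts on the invariant line $L=\{z=0\}$ as the polynomial $f_0=F(0,\cdot)$. It is \emph{unicritical} if $F(z,w)=w^d+c(z)$. A Fatou component $\Omega$ of $f$ is an \emph{extension} of a Fatou component $U$ of $f_0$ if $\{0\}\times U\subset\Omega$.

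\subsection{Main results}
Our aim is a short proof of the main theorem of \cite{JS}.

\begin{theorem}[Ji--Shen]\label{main}
If $f$ is unicritical, then each Fatou component of $f$ is an extension of some Fatou component of $f_0$, and none of them wanders.
\end{theorem}

A few more lines give a positive answer to \cite[Problem 6.1]{JS}.

\begin{theorem}\label{multi}
The conclusion of Theorem \ref{main} holds for every map of the form \eqref{form}.
\end{theorem}

This removes the hypothesis on the critical curve from the global result \cite[Theorem 1.2]{JS}.

\begin{corollary}\label{global}
Suppose that a polynomial skew product $(p(z),q(z,w))$ extends to a holomorphic endomorphism of $\mathbb{P}^2$ of degree at least $2$, and that $p$ has neither parabolic nor Siegel cycles. Then the endomorphism has no wandering Fatou component.
\end{corollary}

There are two intermediate results, both valid for every map \eqref{form}. Write $\xi_n$ for the second coordinate of $f^n$. Let $Y\subset\C$ be a compact set containing no attracting periodic point of $f_0$; superattracting points count as attracting. The first result says that exponential smallness passes backward along orbits.

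\begin{theorem}[Backward stability]\label{stab}
For each $a\in(0,1)$ there are $b\in(0,1)$ and $m_0$ with the following property. Let $X\subset\D\times\C$ be connected, let $m_0\le m\le n$, and suppose that $\xi_j(X)$ meets $Y$ for $m\le j\le n$. Then
\[
\diam\xi_n(X)\le a^n\quad\Longrightarrow\quad\diam\xi_m(X)\le b^m .
\]
\end{theorem}

The second says that, over a typical $z$, few critical orbits can follow a given sequence exponentially closely.

\begin{theorem}[Rare critical passages]\label{rare}
Let $\gamma$ be holomorphic near $0$ with $f_0'(\gamma(0))=0$. Let $(y_i)$ be a sequence in $Y$ and let $\theta\in(0,1)$. For $z\in\D$, let $H_n(z)$ be the set of $j\le n$ such that $\gamma(\lambda^jz)$ is defined and
\[
|\xi_{i-j}(\lambda^jz,\gamma(\lambda^jz))-y_i|\le\theta^i\qquad\text{for all } j\le i\le n .
\]
Then $\#H_n(z)=o(\log n)$ for Lebesgue almost every $z\in\D$.
\end{theorem}

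For Theorem \ref{main} one only needs $\gamma\equiv0$.

\subsection{Previous results}
Lilov \cite{Li} excluded wandering components near a superattracting line. For an attracting line they were excluded by Peters and Smit \cite{PS} when $f_0$ is subhyperbolic, and by Ji when $\lambda$ is small \cite{J1} or $f_0$ is non-uniformly hyperbolic in a suitable sense \cite{J2}. That Fatou components of $f_0$ always extend was shown in \cite{Li,J1}. Peters and Vivas \cite{PV} constructed vertical disks with bounded orbits that never meet these extensions. Hence an argument that works on each vertical line separately cannot succeed.

The only earlier proof of Theorem \ref{main} known to us is that of Ji and Shen \cite{JS}. It adapts the binding argument and parameter exclusion of Jakobson and Benedicks--Carleson. It also relies on the derivative estimates of Levin, Przytycki and Shen \cite{LPS}, on a non-vanishing theorem derived from Levin's work \cite{Le}, and on results of \cite{J1,J2}. The estimates of \cite{LPS} are what ties it to the unicritical case.

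Elliptic lines were studied by Peters and Raissy \cite{PR}. Recently Ye \cite{Ye} excluded wandering components over Siegel disks by a hyperbolic area argument. That argument needs an absolutely continuous invariant probability measure on the base, which a contraction does not have.

\subsection{On the method of proof}
Suppose that a Fatou component $\Omega$ misses $L$. By Theorem \ref{stab}, the escaping set near $L$ is filled by almost horizontal curves. The images of $\Omega$ avoid these curves, and this forces the images of a bidisk in $\Omega$ to shrink exponentially. On a vertical line, such shrinking needs at least a constant times $\log n$ passages through critical points before time $n$. Theorem \ref{rare} allows only $o(\log n)$.

Several ideas are borrowed. Comparing the images of $\Omega$ with the horizontal size of the extended components goes back to \cite{Li,J1}. Theorem \ref{stab} takes the place of \cite[Proposition 5.1]{JS}, and discarding a null set of vertical lines is also an idea of \cite{JS}. Lemmas \ref{dist} and \ref{return} are variants of \cite[Lemma 2.1]{PRo} and \cite[Lemma 1]{Pr}. Przytycki's lemma is used in \cite[Lemma 4.1]{LPS} to bound the degree of pull-backs of exponentially small disks centered at the critical point.

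Two steps account for the simplification. Proposition \ref{degree} extends that degree bound to disks with arbitrary center in $Y$, and this makes derivative estimates unnecessary. Lemma \ref{spread} uses the two-constants theorem of potential theory in place of transversality.

The proofs of Theorems \ref{main} and \ref{multi} quote none of the results on skew products listed above. Besides classical complex analysis, they use Fatou's theorem that a polynomial has finitely many attracting cycles. Sullivan's theorem enters only in passing from ``extension'' to ``non-wandering''.

\subsection{Organization of the paper}
Section 2 contains two one-dimensional lemmas. Theorems \ref{stab} and \ref{rare} are proved in Sections 3 and 4, and Theorem \ref{main} in Section 5. Section 6 deduces Theorem \ref{multi} and Corollary \ref{global}.

\section{Preliminaries}

\subsection{Notation}
Fix $R_0>0$ such that $|F(z,w)|\ge2|w|$ whenever $z\in\D$ and $|w|\ge R_0$. Then
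\begin{equation}\label{escape}
|\xi_j|\le\max(R_0,|\xi_n|)\qquad(0\le j\le n).
\end{equation}
Given $Y$, fix $R\ge R_0$ with $Y\subset B(0,R-1)$. By Fatou's theorem, $Y$ is at positive distance from the attracting cycles of $f_0$.

A \emph{pull-back} of an open disk $B$ by a non-constant polynomial $g$ is a component $W$ of $g^{-1}(B)$. It is simply connected, and $g:W\to B$ is proper. We call the degree of this map the \emph{degree} of $W$. If $g$ is a composition of polynomials of degree $d$, the successive images of $W$ are again pull-backs of $B$. A step that meets no critical point is then injective. So the degree of $W$ is at most $d^k$, where $k$ is the number of steps that meet a critical point.

\subsection{A distortion lemma}

\begin{lemma}\label{dist}
Let $W$ be a pull-back of $B(y,r)$ by $g$, of degree at most $N$. Let $X\subset W$ be connected, with $g(X)\subset\Bbar(y,tr)$. If $\sigma:=128Nt^{1/N}\le1$, then
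\[
\diam X\le\sigma\dist(x,\partial W)\qquad\text{for every }x\in X .
\]
\end{lemma}

\begin{proof}
Let $\psi:\D\to W$ be a Riemann map with $\psi(0)=x$. Then $(g\circ\psi-y)/r$ is a Blaschke product with at most $N$ zeros $\zeta_i$, and its modulus at $\zeta$ is at least $\prod_i(|\zeta-\zeta_i|/2)$. So $\psi^{-1}(X)$ is covered by the disks $\Bbar(\zeta_i,2t^{1/N})$. It is connected and contains $0$, so $|\zeta|\le4Nt^{1/N}=\sigma/32$ on it. For such $\zeta$, Koebe's growth and one-quarter theorems give
\[
|\psi(\zeta)-x|\le4|\zeta||\psi'(0)|\le16|\zeta|\dist(x,\partial W)\le\tfrac{\sigma}{2}\dist(x,\partial W).\qedhere
\]
\end{proof}

\subsection{Quick returns do not contract}

\begin{lemma}\label{return}
There is $\varepsilon>0$ such that the following holds for all small $r>0$. If $y\in Y$, $1\le s\le\varepsilon\log(1/r)$, and $f_0^s(B(y,r))$ meets $B(y,r)$, then
\[
|f_0^s(u)-f_0^s(v)|\ge(1-r^{1/4})|u-v|\qquad\text{for }u,v\in B(y,r^{1/2}).
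\]
In particular, $B(y,r)$ then contains no critical point of $f_0$.
\end{lemma}

\begin{proof}
Let $M\ge2$ bound $|f_0'|$ on $\Bbar(0,R+1)$, and put $\varepsilon=1/(16\log M)$, so that $M^s\le r^{-1/16}$. Write $g=f_0^s$, and choose $x$ with $x,g(x)\in B(y,r)$. By \eqref{escape}, the points $x,f_0(x),\dots,f_0^s(x)$ lie in $\Bbar(0,R)$. Hence $|g-g(x)|\le1$ on $B(x,M^{-s})$, and Cauchy's estimate gives $|g''|\le8r^{-1/8}$ on $B(x,M^{-s}/2)$. For small $r$ this disk contains $B':=\Bbar(y,r^{1/2})$, and
\[
|g'-g'(y)|\le8r^{3/8}\le\delta:=r^{1/4}/4\qquad\text{on }B'.
\]
If $|g'(y)|\ge1-3\delta$, the lemma follows. Otherwise $|g'|\le1-2\delta$ on $B'$, and for $u\in B'$ we get
\[
|g(u)-y|\le r+(1-2\delta)(r^{1/2}+r)\le r^{1/2}+2r-r^{3/4}/2<r^{1/2}.
\]
So $g$ is a contraction of $B'$ into itself, and $f_0$ has an attracting periodic point within $r^{1/2}$ of $Y$. This is impossible for small $r$.
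\end{proof}

\section{Upper bounds for diameters along orbits}

We prove Theorem \ref{stab}, beginning with a statement about $f_0$ alone.

\begin{proposition}\label{degree}
For each $a\in(0,1)$ there is $N$ such that, for all large $n$, all $y\in Y$ and all $0\le l\le n$, every pull-back of $B(y,a^n)$ by $f_0^l$ has degree at most $N$.
\end{proposition}

\begin{proof}
Put $r=a^n$, with $n$ so large that Lemma \ref{return} applies, $(1-r^{1/4})^{-n}\le2$, and $(4n+1)r<r^{1/2}$. Let $V_l$ be the pull-back, and put $V_i=f_0^{l-i}(V_l)$, so that $V_0=B(y,r)$. We show that if a critical point $c$ of $f_0$ lies in both $V_i$ and $V_{i+s}$, where $1\le i<i+s\le l$, then $s>\varepsilon\log(1/r)$. It follows that each critical point lies in at most $1+1/(\varepsilon\log(1/a))$ of the sets $V_1,\dots,V_l$, which proves the proposition.

Suppose that $s\le\varepsilon\log(1/r)$. Put $g=f_0^s$, $k_0=\lfloor i/s\rfloor+1\le n$, and $U_k=V_{ks}$ for $0\le k\le k_0$. For $k<k_0$ we have
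\[
g(U_{k+1})=U_k,\qquad f_0^{i-ks}(c)\in U_k\cap U_{k+1}.
\]
The case $k=0$ shows that $g(V_0)$ meets $V_0$, so the inequality of Lemma \ref{return} holds for $g$. We claim that
\[
\diam U_k\le2r(1-r^{1/4})^{-k}\le4r,\qquad U_k\subset\Bbar(y,(4k+1)r)\qquad(0\le k\le k_0).
\]
This is clear for $k=0$. Assume it for some $k<k_0$. The set $U_{k+1}\cap B(y,r^{1/2})$ meets $U_k$, and by Lemma \ref{return} its diameter is at most $(1-r^{1/4})^{-1}\diam U_k$. So it lies in $\Bbar(y,(4k+5)r)$, a compact subset of $B(y,r^{1/2})$. As $U_{k+1}$ is connected, this set is all of $U_{k+1}$. The claim follows.

Thus all the $U_k$ lie in $B(y,r^{1/2})$, where $g$ is injective. So $f_0^{k_0s}$ is injective on $V_{k_0s}$. Since $k_0s>i\ge1$, the map $f_0$ is injective on $V_i$. This contradicts $c\in V_i$.
\end{proof}

To pass from $f_0$ to $f$, we stop at the first time the image of $X$ is small. Before that time, the images are much larger than the perturbation.

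\begin{proof}[Proof of Theorem \ref{stab}]
Increasing $a$, we may assume $a^2>|\lambda|$. Let $N$ be given by Proposition \ref{degree} for $a^{1/2}$. Put $b=a^{1/(3N)}$ and $T=2(128N)^N$, and take $m_0$ large in terms of these constants. We may assume that $n$ is the least index $\ge m$ with $\diam\xi_n(X)\le a^n$, and that $n>m$.

Put $r=a^n$ and pick $y\in\xi_n(X)\cap Y$. For $\rho\le r^{1/2}$ and $l\le n$, all pull-backs of $B(y,\rho)$ by $f_0^l$ have degree at most $N$. Set $X_n=\Bbar(y,r)$ and $X_j=\xi_j(X)$ for $m\le j<n$. These sets are connected, and $\diam X_j>a^j$ for $m\le j\le n$. By \eqref{escape} they lie in $\Bbar(0,R)$, where $|F(z,w)-f_0(w)|\le C|z|$. Since $C|\lambda|^j\le a^{2j}$ for $j\ge m_0$,
\begin{equation}\label{noise}
\text{each point of $f_0(X_j)$ is within $a^{2j}$ of a point of $X_{j+1}$}\qquad(m\le j<n).
\end{equation}

We show by downward induction on $j$ that
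\[
f_0^{n-j}(X_j)\subset\Bbar(y,r_j),\qquad\text{where }r_j:=r+2Tr\sum_{i=j}^{n-1}a^{i-1}\le2r .
\]
This is clear for $j=n$. Assume it for $j+1$, and put $g=f_0^{n-j-1}$. Let $W$ be the pull-back of $B(y,Tr)$ by $g$ that contains $X_{j+1}$; note that $Tr\le r^{1/2}$. Lemma \ref{dist} applies with $t=2/T$ and $\sigma=1$. It gives $B(x,a^{j+1})\subset W$ for every $x\in X_{j+1}$. On this disk $|g-g(x)|\le2Tr$, so by the Schwarz lemma
\[
|g(u)-g(x)|\le2Tr\,a^{j-1}\qquad\text{whenever }|u-x|\le a^{2j}.
\]
Together with \eqref{noise}, this completes the induction.

Finally, apply Lemma \ref{dist} to $X_m$ and the pull-back of $B(y,r^{1/2})$ by $f_0^{n-m}$ that contains it, with $t=2r^{1/2}$. This pull-back lies in $\Bbar(0,R)$, so
\[
\diam X_m\le128NR\,(2a^{n/2})^{1/N}\le b^m .\qedhere
\]
\end{proof}

\section{Rare passages through the critical points}

We prove Theorem \ref{rare}. Put $c=\gamma(0)$ and $\kappa=\frac12\log(1/|\lambda|)$. For large $j$ and all $i\ge j$, the function
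\[
h_{j,i}(z)=\xi_{i-j}(\lambda^jz,\gamma(\lambda^jz))-y_i
\]
is holomorphic near the disk $\{|z|\le e^{\kappa j}\}$, and $h_{j,i}(0)=f_0^{i-j}(c)-y_i$. The $y_i$ are bounded, and $F$ is bounded on bounded sets. So there is $M>1$, independent of $i$ and $j$, such that on this disk
\begin{equation}\label{step}
|h_{j,j}(z)|\le M,\qquad\text{and}\qquad|h_{j,i}(z)|\le1\ \Longrightarrow\ |h_{j,i+1}(z)|\le M .
\end{equation}
For $m\ge j$ consider the compact set
\[
E_{j,m}=\{z\in\overline{\D}:\ |h_{j,i}(z)|\le\theta^i\text{ for }j\le i\le m\}.
\]
The next lemma says that if $E_{j,m}$ is not very small, then the critical orbit of $f_0$ itself comes close to $y_m$.

\begin{lemma}\label{spread}
Fix $Q\ge2$. If $j$ is large, $j\le m\le Qj$, and $\area(E_{j,m})\ge j^{-3}$, then $|f_0^{m-j}(c)-y_m|\le M\theta^{m/2}$.
\end{lemma}

\begin{proof}
Write $E=E_{j,m}$ and $h_i=h_{j,i}$. The potential
\[
G(z)=2\log j+\frac1{\area(E)}\int_E\log|z-\zeta|\,d\!\area(\zeta)
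\]
is continuous on $\C$ and harmonic off $E$, and $G(0)\le2\log j$. Among sets of a given area, the mean of $\log|z-\zeta|$ is least for a disk centered at $z$. Hence $G\ge\frac12\log j-2\ge1$ for large $j$. Also $G(z)\ge2\log j+\log(|z|-1)$ for $|z|\ge2$. Therefore $G(z)\ge\log|z|$ everywhere, and $\{G\le t\}$ is a compact subset of $\{|z|\le e^{\kappa j}\}$ for $0<t\le\kappa j$.

Suppose that $|h_i|\le M$ on $\{G\le t\}$, for such a $t$ and some $j\le i\le m$. The function $\log|h_i/M|+i(1-G/t)\log(1/\theta)$ is subharmonic on $\{G<t\}\setminus E$. It is at most $0$ on $\{G=t\}$ and on $E$. By the maximum principle,
\begin{equation}\label{two}
|h_i|\le M\theta^{\,i(1-G/t)}\qquad\text{on }\{G\le t\}.
\end{equation}
Define $A>0$ by $M\theta^A=1$, and let $j\ge2A$. As $i\ge j$, \eqref{two} gives $|h_i|\le1$ on $\{G\le(1-A/j)t\}$. By \eqref{step}, $|h_{i+1}|\le M$ there.

Start with $i=j$ and $t=\kappa j$, and repeat this step $m-j$ times. We obtain $|h_m|\le M$ on $\{G\le t\}$, where
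\[
t=\kappa j(1-A/j)^{m-j}\ge\kappa e^{-2AQ}j .
\]
For large $j$ we have $G(0)\le t/2$, so \eqref{two} gives $|h_m(0)|\le M\theta^{m/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rare}]
Fix an integer $Q\ge2$. Consider the sets $E_{j,m}$ with $j\le m\le Qj$ and $\area(E_{j,m})<j^{-3}$. The sum of their areas is finite. By the Borel--Cantelli lemma, almost every $z\in\D$ lies in only finitely many of them. Fix such a $z$.

Let $m\in H_n(z)$ be larger than a constant that depends on $z$ and $Q$ but not on $n$, and put $r=\theta^{m/3}$. If $j\in H_n(z)\cap[m/Q,m]$, then $z\in E_{j,m}$, so $\area(E_{j,m})\ge j^{-3}$. By Lemma \ref{spread},
\[
f_0^{m-j}(c)\in B(y_m,r).
\]
Taking $j=m$ shows that $B(y_m,r)$ contains the critical point $c$. If $j<j'$ are two such indices, then $f_0^{j'-j}(B(y_m,r))$ meets $B(y_m,r)$. So Lemma \ref{return} forces $j'-j>\varepsilon\log(1/r)$. Hence
\[
\#\bigl(H_n(z)\cap[m/Q,m]\bigr)\le N_0:=1+\frac3{\varepsilon\log(1/\theta)},
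\]
and $N_0$ does not depend on $Q$.

Apply this to the largest element $m$ of $H_n(z)$, then to the largest element below $m/Q$, and so on. We get $\#H_n(z)\le N_0\log n/\log Q+O(1)$. For almost every $z$ this holds for all integers $Q\ge2$, which proves the theorem.
\end{proof}

\section{Non-wandering Fatou components}

Let $\K$ be the set of points with bounded $f$-orbit, let $\Omega_\infty$ be its complement, and let $K_0$ be the filled Julia set of $f_0$. As in one variable, the Fatou set of $f$ is the union of $\Omega_\infty$ and the interior of $\K$. The set $\Omega_\infty$ is connected by the maximum principle on vertical lines, and it extends the basin of infinity of $f_0$.

Choose $\eta>0$ such that $B(\zeta,2\eta)\subset K_0$ for every attracting periodic point $\zeta$ of $f_0$. Let $R_1\ge R_0$ bound $|F|$ on $\D\times\Bbar(0,R_0)$. From now on
\[
Y=\{w:\ |w|\le R_1,\ \dist(w,\C\setminus K_0)\le\eta\},
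\]
and $b$, $m_0$ are given by Theorem \ref{stab} for $a=1/2$.

A \emph{level curve} is a connected component $\Gamma$ of a set $\{\xi_n=y\}\subset\D\times\C$. It is open and closed in that set, and $\xi_n(z,\cdot)$ is a monic polynomial. By the argument principle, the number of points of $\Gamma$ over $z$, counted with multiplicity, does not depend on $z$, and symmetric functions of these points are holomorphic in $z$. In particular, every level curve meets $L$.

\begin{lemma}\label{curve}
For $m\ge m_0$, every $x\in\Omega_\infty$ lies on a level curve $\Gamma\subset\Omega_\infty$ with $\diam\xi_m(\Gamma)\le b^m$.
\end{lemma}

\begin{proof}
Let $n\ge m$ be least with $|\xi_n(x)|\ge R_0$, and let $\Gamma$ be the level curve of $\xi_n$ through $x$. Then $\Gamma\subset\Omega_\infty$. If $n=m$ we are done. Otherwise $|\xi_n(x)|\le R_1$. Take $(0,u)\in\Gamma$. For $j\le n$, the point $f_0^j(u)\in\xi_j(\Gamma)$ lies outside $K_0$ and, by \eqref{escape}, in $\Bbar(0,R_1)$. So it lies in $Y$, and Theorem \ref{stab} applies to $X=\Gamma$.
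\end{proof}

\begin{lemma}\label{bulge}
If $m\ge m_0$ and $B(v,2b^m)\subset K_0$, then $\xi_m^{-1}(B(v,b^m))\subset\K$. Consequently $\{0\}\times U$ lies in the Fatou set of $f$ for every Fatou component $U$ of $f_0$.
\end{lemma}

\begin{proof}
Suppose that $x\in\Omega_\infty$ and $\xi_m(x)\in B(v,b^m)$. The curve given by Lemma \ref{curve} contains a point $(0,u)$. Then $f_0^m(u)$ lies in $B(v,2b^m)$ but not in $K_0$, a contradiction. This proves the first assertion. Applying $f^m$, we get $B(0,|\lambda|^m)\times B(v,b^m)\subset\K$. If $v$ is interior to $K_0$, this holds for large $m$, so $(0,v)$ is interior to $\K$.
\end{proof}

\begin{lemma}\label{shrink}
Let $\Omega$ be a Fatou component of $f$ that misses $L$. Then $\xi_m(\Omega)\subset Y$ for all large $m$, and $\diam\xi_m(B)=O(b^m)$ for every closed bidisk $B\subset\Omega$.
\end{lemma}

\begin{proof}
Note that $\Omega\subset\K$. Let $m\ge m_0$. We first show that
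\begin{equation}\label{near}
B(v,2b^m)\not\subset K_0\qquad\text{for every }v\in\xi_m(\Omega).
\end{equation}
Otherwise, by Lemma \ref{bulge}, the set $\{\xi_m=v\}$ lies in the interior of $\K$. Then $\Omega$ contains a whole level curve, and so meets $L$. This proves \eqref{near}, and hence the first assertion.

Next we show that there is no holomorphic map $\varphi:B(v,4b^m)\to\Omega$ with $\xi_m\circ\varphi=\mathrm{id}$. Suppose that there is one, and let $\varphi_1$ be its first coordinate. By \eqref{near}, there is $u\notin K_0$ with $f_0^m(u)\in B(v,2b^m)$. By Lemma \ref{curve}, $(0,u)$ lies on a level curve $\Gamma\subset\Omega_\infty$ with $\xi_m(\Gamma)\subset B(v,3b^m)$. The function
\[
P(z,w)=\prod_{x\in\Gamma\cap(\{z\}\times\C)}(w-\xi_m(x)),
\]
with factors repeated according to multiplicity, is holomorphic on $\D\times\C$. It has no zero with $|w-v|=3b^m$. So the number of zeros of $w\mapsto P(t\varphi_1(w),w)$ in $B(v,3b^m)$ is the same for all $t\in[0,1]$. It is positive for $t=0$. A zero $w$ for $t=1$ gives a point $x\in\Gamma$ with $f^m(x)=f^m(\varphi(w))$. This is impossible, because $x$ escapes and $\varphi(w)$ does not.

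By Bloch's theorem, a holomorphic function $h$ on $\D$ has an inverse branch on some disk of radius $\beta|h'(0)|$, where $\beta>0$ is an absolute constant. It follows that $|(\xi_m\circ\psi)'(0)|\le4b^m/\beta$ for every holomorphic $\psi:\D\to\Omega$. Applying this to affine disks of a fixed radius centered in $B$, we get $\|d\xi_m\|=O(b^m)$ on $B$.
\end{proof}

Now consider the following condition. Unicritical maps satisfy it with all $\gamma_k\equiv0$.
\begin{itemize}
\item[(H)] There are holomorphic functions $\gamma_1,\dots,\gamma_{d-1}$ near $0$ such that, for small $z$, the critical points of $F(z,\cdot)$ are $\gamma_1(z),\dots,\gamma_{d-1}(z)$.
\end{itemize}

\begin{proposition}\label{meet}
If $f$ satisfies \textup{(H)}, then every Fatou component of $f$ meets $L$.
\end{proposition}

\begin{proof}
Suppose that a component $\Omega$ misses $L$. Take a closed bidisk $\Delta\times D\subset\Omega$, and fix $a\in(b^{1/2},1)$. By Lemma \ref{shrink}, there is a sequence $(y_n)$ in $Y$ such that
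\[
\xi_n(\Delta\times D)\subset Y\cap B(y_n,a^{2n})\qquad\text{for all large }n .
\]
For $z\in\Delta$ and large $n$, let $W_n(z)$ be the pull-back of $B(y_n,a^n/2)$ by $\xi_n(z,\cdot)$ that contains $D$. Let $N_n(z)$ be its degree.

\emph{Lower bound.} By \eqref{escape}, $W_n(z)\subset\Bbar(0,R)$. If $n$ is large and $N_n(z)\le\sqrt n$, then Lemma \ref{dist} gives
\[
\diam D\le128R\sqrt n\,(2a^n)^{1/\sqrt n}.
\]
The right side tends to $0$. Hence $N_n(z)>\sqrt n$ for all large $n$ and all $z\in\Delta$.

\emph{Upper bound.} Apply Theorem \ref{stab}, with the present $a$, to $X=\{z\}\times W_n(z)$. For large $j$, the set $\xi_j(X)$ contains points of $Y\cap B(y_j,a^{2j})$. So there are $\theta\in(0,1)$ and $j_0$, independent of $z$ and $n$, such that
\[
\xi_j(X)\subset B(y_j,\theta^j)\qquad(j_0\le j\le n).
\]
Take $j_0$ so large that (H) applies on $B(0,|\lambda|^{j_0})$. Suppose that $j_0\le j<n$ and that $\xi_j(X)$ contains a critical point $\gamma_k(\lambda^jz)$ of $F(\lambda^jz,\cdot)$. Then $\xi_{i-j}(\lambda^jz,\gamma_k(\lambda^jz))\in\xi_i(X)$ for $j\le i\le n$. So $j$ belongs to the set $H_n(z)$ of Theorem \ref{rare} for $\gamma=\gamma_k$. For almost every $z\in\Delta$ there are therefore only $o(\log n)$ such $j$, and
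\[
N_n(z)\le d^{\,j_0+o(\log n)}=n^{o(1)} .
\]
This contradicts the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Omega$ be a Fatou component of $f$. By Proposition \ref{meet} it contains a point $(0,u)$. The iterates of $f_0$ are normal near $u$, so $u$ lies in a Fatou component $U$ of $f_0$. By Lemma \ref{bulge}, $\{0\}\times U\subset\Omega$. By Sullivan's theorem, $f_0^k(U)=f_0^l(U)$ for some $k<l$. Then $f^k(\Omega)$ and $f^l(\Omega)$ intersect, so they lie in the same Fatou component of $f$.
\end{proof}

\section{The multicritical case}

\begin{proof}[Proof of Theorem \ref{multi}]
Condition (H) was used only in Proposition \ref{meet}. So it suffices to show that every component $\Omega$ of the interior of $\K$ meets $L$. By Puiseux's theorem, there is $k\ge1$ such that the roots of $\partial_wF(t^k,w)$ are holomorphic functions of $t$ near $0$. Choose $\mu$ with $\mu^k=\lambda$. Then
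\[
\tilde f(t,w)=(\mu t,F(t^k,w))
\]
has the form \eqref{form} and satisfies (H). The map $\pi(t,w)=(t^k,w)$ is an open surjection of $\D\times\C$ onto itself, and $\pi\circ\tilde f=f\circ\pi$. So $\pi^{-1}(\K)$ is the set of points with bounded $\tilde f$-orbit. Let $\tilde\Omega$ be a component of its interior that meets $\pi^{-1}(\Omega)$. Then $\pi(\tilde\Omega)$ is an open connected subset of $\K$ that meets $\Omega$, so it lies in $\Omega$. By Proposition \ref{meet}, $\tilde\Omega$ meets $L$. Hence so does $\Omega$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{global}]
We follow the reduction in \cite[Section 5]{JS}. By Lilov's theorem \cite{Li}, there is no wandering Fatou component in the basin of the line at infinity, or over the basin of a superattracting cycle of $p$. Any other Fatou component $\Omega$ has bounded orbits, so it lies over a bounded Fatou component of $p$. By Sullivan's theorem and the hypothesis, it lies over the basin of an attracting cycle with non-zero multiplier. Let $s$ be the period. Over a small disk about a point of the cycle, a Koenigs coordinate and a rescaling of $w$ put the $s$-th iterate in the form \eqref{form}. Some forward image of $\Omega$ meets a Fatou component of this local map. That component lies in a Fatou component of the endomorphism, and it is eventually periodic by Theorem \ref{multi}. Hence $\Omega$ does not wander.
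\end{proof}

\end{document}
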